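\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newcommand{\tB}{\tau_\mathrm{BCOV}}
\newcommand{\ctop}{c_\mathrm{top}}
\newcommand{\csub}{c_{\mathrm{top}-1}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\Trs}{\mathrm{Tr_s}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemme}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

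\title{BCOV invariant and stacky blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhang computed the change of the BCOV invariant of a Calabi-Yau pair under a blow-up. We define the invariant for pairs on compact K\"ahler orbifolds and compute its change under blow-ups and root constructions. We deduce a McKay correspondence: the BCOV invariants of a projective Calabi-Yau orbifold and of a crepant resolution differ by a topological constant. This proves a conjecture of Yoshikawa, in every dimension and for arbitrary isotropy groups. We evaluate the constant, modulo rational multiples of $\log\pi$ and of logarithms of primes, in terms of the Gamma function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The genus one amplitude of Bershadsky, Cecotti, Ooguri and Vafa \cite{bcov} is a weighted sum of holomorphic analytic torsions. It can be normalized so as to depend only on the complex structure of a Calabi-Yau manifold. This was done by Fang, Lu and Yoshikawa \cite{fly} in dimension three, and by Eriksson, Freixas i Montplet and Mourougane \cite{efm} in general. Zhang \cite{z} extended this BCOV invariant to manifolds with a pluricanonical divisor and proved a blow-up formula. Fu and Zhang \cite{fz} deduced its birational invariance, and used resolutions to define it for Calabi-Yau varieties with klt singularities.

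For quotient singularities there is a second candidate, built from the analytic torsion of the orbifold. Yoshikawa \cite{yo} constructed it for three-dimensional Calabi-Yau orbifolds with abelian isotropy groups and proposed the following statement \cite[Conjecture 8.9]{yo}.

\begin{conj}\label{conj}
The ratio of the BCOV invariants of a Calabi-Yau orbifold and of a crepant resolution depends only on the topological type of the resolution.
\end{conj}

He verified it for Borcea-Voisin orbifolds by computing both sides. Dai and Yoshikawa \cite[Problem 9.10]{dy} asked whether the orbifold invariant is a birational invariant, and noted that its relation to the invariant of \cite{fz} was unknown. For Hodge numbers and elliptic genera, the McKay correspondence is known \cite{ba,ya,bl}.

We extend Zhang's formula to orbifolds and to root constructions. This proves Conjecture \ref{conj} and shows that the question of Dai and Yoshikawa has a negative answer.

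\medskip
\noindent\textbf{Notations.}
An orbifold $Z$ is a smooth separated complex Deligne-Mumford stack. Its isotropy groups $G_x$ need not act faithfully on $T_xZ$; if they do, $Z$ is called effective. The coarse space is $|Z|$, and $H^k(Z)=H^k(|Z|,\Q)$, $\chi(Z)=\chi(|Z|)$. An integral over a chart $[U/G]$ is $|G|^{-1}\int_U$.

The inertia orbifold $\I Z$ consists of the pairs $(x,g)$ with $g\in G_x$. Thus $\I^2Z=\I(\I Z)$ consists of the triples $(x,g,h)$ with $gh=hg$. Under an integral sign, $\ctop$ and $\csub$ are the two highest Chern forms of the tangent bundle of the domain of integration. Integration against the Euler characteristic is written $\int\cdot\,d\chi$. The Gauss-Bonnet formula gives
\begin{equation}\label{gb}
\int_Z\ctop=\int_{|Z|}|G_x|^{-1}d\chi(x)\;,\qquad \int_{\I Z}\ctop=\chi(Z)\;.
\end{equation}
We write $dd^c=\db\partial/2\pi i$.

\medskip
\noindent\textbf{BCOV torsion.}
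Let $(Z,\omega)$ be a connected compact K\"ahler orbifold of dimension $m$. Set
\[
\lambda(Z)=\bigotimes_k\big(\det H^k(Z)\big)^{(-1)^k(k-m)}\;,\qquad
\xi_Z=\sum_p(-1)^p\Big(p-\frac m2\Big)\Omega^p_Z\;.
\]
The images of the groups $H^k(|Z|,\Z)$ give a generator $\sigma_Z\in\lambda(Z)$, up to sign. Let $\theta_p(s)=\sum_q(-1)^{q+1}q\,\zeta_{p,q}(s)$, where $\zeta_{p,q}$ is the zeta function of the Dolbeault Laplacian on $(p,q)$-forms. With the normalizations of \cite{z}, define
\[
\tB(Z,\omega)=\log|\sigma_Z|_{L^2}+\sum_p(-1)^p\Big(p-\frac m2\Big)\theta_p'(0)\;.
\]
This is the logarithmic norm of $\sigma_Z$ for the Quillen metric attached to $\xi_Z$. For disconnected $Z$ we sum over the components. For manifolds it is the BCOV torsion of \cite{z}, because the topological torsion vanishes \cite[\S 2.7]{z}.

\medskip
\noindent\textbf{BCOV invariant.}
A \emph{Calabi-Yau pair} $(\X,\gamma)$ is a compact K\"ahler orbifold with a meromorphic section $\gamma$ of $K_\X^d$, $d>0$, such that
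\[
\mathrm{div}(\gamma)=\sum_{j}d(a_j-1)D_j\;,\qquad a_j\in\Q\setminus\{0\}\;,
\]
where the $D_j$ form a simple normal crossing divisor. The value $a_j=1$ is allowed. For a set $J$ of indices, put $D_J=\bigcap_{j\in J}D_j$ and $w_J=\prod_{j\in J}(1-a_j)/a_j$. We define
\[
\chi(\X,\gamma)=\sum_Jw_J\chi(\I D_J)\;,\qquad
\tau(\X,\gamma)=\sum_Jw_J\tB(\I D_J,\omega)+\text{corrections}\;.
\]
The corrections are given in \eqref{deftau} and make $\tau(\X,\gamma)$ independent of $\omega$. For manifolds this is the invariant $\tau_d$ of \cite{z}.

If $\X$ is connected and effective of dimension $n$, and $\gamma$ has neither zeros nor poles, we call $\X$ a \emph{Calabi-Yau orbifold} and set
\begin{equation}\label{norm}
\tau(\X)=\tau(\X,\gamma)+\frac{\chi(\I\X)}{12}\log\Big((2\pi)^{-n}\int_\X|\gamma\overline\gamma|^{1/d}\Big)\;.
\end{equation}
For a Ricci flat metric this is $\tB(\I\X,\omega)+\frac1{12}\chi(\I\X)\log\mathrm{Vol}(\X)$. In the setting of \cite{yo}, the twisted sectors are curves and points, and Poincar\'e duality turns this expression into the logarithm of Yoshikawa's invariant. The two differ only by a topological normalization, which involves $\log2\pi$, the orders of the isotropy groups and the discriminants of the Poincar\'e pairings.

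\medskip
\noindent\textbf{Blow-up formula.}
Let $Y\subseteq\X$ be a connected closed suborbifold of codimension $c$, having normal crossings with the $D_j$. Let $N$ be its normal bundle. A \emph{stacky blow-up} $f:\X'\to\X$ along $Y$ is either the blow-up of $Y$, in which case we put $r=1$, or the $r$-th root construction along $Y$, when $Y$ is one of the $D_j$. Let $E$ be the exceptional divisor. Its coefficient for $f^*\gamma$ is
\[
a_E=ra_Y\;,\qquad\text{where}\quad a_Y=c+\sum_{D_j\supseteq Y}(a_j-1)\;.
\]
We assume only that $a_Y\neq0$. Set
\[
\Delta(f)=\tau(\X',f^*\gamma)-\tau(\X,\gamma)-\ell(f)\;.
\]
Here $\ell(f)$, defined in \eqref{defl}, is a rational combination of logarithms of lattice indices in cohomology. It vanishes for blow-ups of manifolds.

For $y\in Y$, choose coordinates $z_1,\dots,z_c$ on $N_y$ in which the divisors $D_j\supseteq Y$ define the hyperplanes $z_j=0$. After replacing $d$ by a multiple, the form $(dz_1\cdots dz_c)^d\prod_jz_j^{d(a_j-1)}$ makes $[\PP(N_y\oplus\C)/G_y]$ a Calabi-Yau pair. Let $f_y$ be its stacky blow-up at the origin, of the same kind as $f$. We call $f_y$ the \emph{linear model} of $f$ at $y$.

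\begin{thm}\label{thmA}
We have $\chi(\X',f^*\gamma)=\chi(\X,\gamma)$ and
\[
\Delta(f)=\int_{|Y|}\Big(\prod_{j\,:\;y\in D_j,\ Y\not\subseteq D_j}a_j^{-1}\Big)\,\Delta(f_y)\,d\chi(y)\;.
\]
\end{thm}

For a blow-up of a manifold, $\Delta(f_y)$ is constant and the remaining integral is the number $\chi_d(Y,D_Y)$ of \cite{z}. Together with the formula for projective bundles, this is the main theorem of \cite{z}, without its positivity hypothesis on the multiplicities.

\medskip
\noindent\textbf{McKay correspondence.}
Let $\X$ be a projective Calabi-Yau orbifold and let $X=|\X|$. A crepant resolution is a birational morphism $\widetilde X\to X$ from a projective manifold on which $\gamma$ has neither zeros nor poles.

\begin{thm}\label{thmB}
There is a universal real function $\mathfrak c(G,V)$ of a finite group $G$ and a complex representation $V$ such that, for all $\X$ and $\widetilde X$ as above,
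\[
\tau(\X)-\tau(\widetilde X)=\int_X\mathfrak c(G_x,T_x\X)\,d\chi(x)+\log q\;.
\]
Here $q$ is a positive rational number which depends only on the homeomorphism type of the diagram $|\I\X|\to X\leftarrow\widetilde X$.
\end{thm}

The orbifolds of \cite{yo} satisfy $h^{2,0}=0$, hence are projective. So Conjecture \ref{conj} holds, the topological type being understood to include the isotropy representations (see Remark \ref{remtype}).

To evaluate the constant, write $\equiv$ for equality modulo
\[
\LL=\Q\log\pi+\sum_{p\text{ prime}}\Q\log p\;.
\]
Let $\Lambda(\theta)$ be the derivative at $s=0$ of $\sum_{n\geqslant1}n^{-s}\sin n\theta$. If $e^{i\theta}\neq1$ is a $k$-th root of unity, Lerch's formula gives
\[
\Lambda(\theta)=\sum_{b=1}^{k-1}\sin(b\theta)\log\Gamma\Big(\frac bk\Big)-\frac12\cot\Big(\frac\theta2\Big)\log k\;.
\]
For $(x,g,h)\in\I^2Z$, let $e^{i\theta_\alpha}$ be the eigenvalues different from $1$ of $h$ on $(T_xZ)^g$. Set
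\[
\kappa_Z(x,g,h)=-\sum_{\alpha,\beta}\Lambda(\theta_\alpha)\cot\frac{\theta_\beta}2\;,\qquad
\kappa(Z)=\int_{\I^2Z}\kappa_Z\,\ctop\;.
\]

\begin{thm}\label{thmC}
Let $\X_1,\X_2$ be projective Calabi-Yau orbifolds, related by a birational map which matches their pluricanonical forms. Then
\[
\tau(\X_1)-\tau(\X_2)\equiv\kappa(\X_1)-\kappa(\X_2)\;.
\]
In particular, the constant in Theorem \ref{thmB} is congruent to $\kappa(\X)$.
\end{thm}

\begin{cor}\label{cor}
Let $C=\C/\Z[e^{2\pi i/3}]$ and $\X=[C^3/\mu_3]$, and let $\widetilde X$ be the blow-up of $C^3/\mu_3$ at its $27$ singular points. Then
\[
\tau(\X)\equiv0\;,\qquad\tau(\widetilde X)\equiv162\log\Gamma(1/3)\not\equiv0\;.
\]
Hence the orbifold BCOV invariant is not a birational invariant, and it differs from the invariant of \cite{fz}.
\end{cor}

Formulas of Chowla-Selberg type for BCOV invariants of manifolds were obtained earlier in \cite{efm2}. The function $\mathfrak c$ is constructed from finitely many linear models for each $(G,V)$. We do not obtain a closed formula for the part of the constant lying in $\LL$.

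The plan of the proof of Theorem \ref{thmA}, a deformation to the normal cone followed by an adiabatic limit, is Zhang's. The analytic input is Ma's theory of Quillen metrics on orbifolds \cite{ma05,ma21}. Zhang also uses Bismut's blow-up formula and Bismut's vanishing theorem for de Rham torsion forms \cite{b04}, which concern manifolds. We prove substitutes for both in \S\ref{s3}. Theorem \ref{thmB} then rests on destackification \cite{be,br}, and Theorem \ref{thmC} on the arithmetic Lefschetz formula \cite{kr}.

\section{Preliminaries}

\subsection{Characteristic forms}
At $(x,h)\in\I Z$, let $T_\zeta$ be the $\zeta$-eigenbundle of $h$ on $TZ$, and let $\Td_h$, $\ch_h$ be the equivariant Todd and Chern character forms. Let $x_\alpha$ be the Chern roots of $TZ$, with eigenvalues $e^{i\theta_\alpha}$. Evaluating $\prod_\alpha(1-te^{-x_\alpha-i\theta_\alpha})$ and its derivative at $t=1$ gives
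\begin{equation}\label{char}
\begin{split}
\Td_h(TZ)\sum_p(-1)^p\ch_h(\Omega_Z^p)&=\ctop\;,\\
\Td_h(TZ)\,\ch_h(\xi_Z)&=-\frac12\ctop\sum_\alpha\coth\frac{x_\alpha+i\theta_\alpha}2\\
&=-\csub+\frac i2\,\ct\cdot\ctop-\ctop\sum_\zeta\phi(\zeta)c_1(T_\zeta)+\cdots\;.
\end{split}
\end{equation}
Here $\ct=\sum\cot(\theta_\alpha/2)$, summed over the eigenvalues different from $1$. Moreover $\phi(1)=1/12$ and $\phi(e^{i\theta})=1/(4\sin^2(\theta/2))$ otherwise. The dots are terms of higher degree.

On $\I^2Z$, the pull-back of $TZ$ splits into joint eigenbundles $T_{\zeta',\zeta}$ of $(g,h)$. The group $\mathrm{SL}_2(\Z)$ acts on $\I^2Z$ over $Z$, through a finite quotient, by $(g,h)\mapsto(g^ah^b,g^{a'}h^{b'})$.

\begin{lemme}\label{avg}
Let $\psi$ be a function from the roots of unity to a $\Q$-vector space, with $\sum_{\zeta^k=1}\psi(\zeta)=k^2\psi(1)$ for all $k$. Then the average of $\sum_\zeta\psi(\zeta)c_1(T_{1,\zeta})$ under $\mathrm{SL}_2(\Z)$ is $\psi(1)c_1(TZ)$. The function $\phi$ satisfies the hypothesis.
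\end{lemme}
\begin{proof}
Let $\Psi(\zeta',\zeta)$ equal $\psi(\zeta)$ if $\zeta'=1$, and $0$ otherwise. The coefficient of $c_1(T_{\zeta',\zeta})$ in the average is the mean of $\Psi$ on the orbit of $(\zeta',\zeta)$. This orbit consists of all pairs of the same order. By hypothesis, $\Psi$ has mean $\psi(1)$ on each $\mu_k^2$. By induction on $k$, it has mean $\psi(1)$ on the pairs of order exactly $k$. The last assertion is the identity $\sum_{b=1}^{k-1}\sin^{-2}(\pi b/k)=(k^2-1)/3$.
\end{proof}

We will also use the following facts from \cite[\S2.3]{z}. Their proofs are local and apply equivariantly on charts.

\smallskip
\noindent(BC) Let $V'\subseteq V$ be a holomorphic subbundle, with metrics $g+\e^{-1}g''$ on $V$, where $g''$ is a metric on $V/V'$. Give all subquotients the induced metrics, and let $\e\to0$. The characteristic forms of $V$ tend to those of $V'\oplus V/V'$. The Bott-Chern forms of $V'\subseteq V$, and of the induced filtrations of $\Lambda^pV^*$, tend to $0$. If a subbundle $V_1$ contains $V'$ or maps onto $V/V'$, the Bott-Chern form of $V_1\subseteq V$ tends to that of the associated graded bundles.

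\subsection{Quillen metrics on orbifolds}
We use three theorems of Ma. In them, all orbifolds are compact K\"ahler and all bundles are Hermitian.

\smallskip
\noindent(Q1) \emph{Anomaly formula} \cite{ma05}. A change of metrics changes $\log\|\cdot\|^2$ on $\det H^\bullet(Z,V)$ by the integral over $\I Z$ of the Bott-Chern form of $\Td_h(TZ)\ch_h(V)$. Thus, for metrics depending on a parameter in $\PP^1$,
\[
dd^c\log\|\cdot\|^2=-\Big[\int_{\I Z}\Td_h(TZ)\ch_h(V)\Big]^{(1,1)}\;.
\]
The norm of the isomorphism of determinants given by an exact sequence of bundles is computed in the same way from its Bott-Chern form.

\smallskip
\noindent(Q2) \emph{Immersion formula} \cite{ma05}. Let $W\subseteq Z$ be a smooth divisor and $V$ a bundle on $W$, resolved by $0\to V_1\to V_0\to V\to0$. The logarithmic norm of the induced isomorphism of determinants is the integral of a current on $\I Z$ plus the integral of a form on $\I W$. Both are given by universal local formulas, involving Bott-Chern currents, Bott-Chern forms and characteristic forms. They vary continuously in smooth families. The current vanishes where $V_1\to V_0$ is an isometry.

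\smallskip
\noindent(Q3) \emph{Submersion formula} \cite{ma21}. Let $\pi:Z\to S$ be a submersion such that $R^\bullet\pi_*V$ is locally free, with its $L^2$-metric. For the canonical section of $\det H^\bullet(Z,V)\otimes\det H^\bullet(S,R^\bullet\pi_*V)^{-1}$, the number $\log\|\cdot\|^2$ is the sum of two terms. The first is $\int_{\I S}\Td_h(TS)\,\mathcal T(V)$, where $\mathcal T(V)$ is the equivariant torsion form. The second is the integral over $\I Z$ of $\ch_h(V)$ times the Bott-Chern Todd form of $0\to T_{Z/S}\to TZ\to\pi^*TS\to0$. One has $\mathcal T(V\otimes\pi^*V')=\ch_h(V')\mathcal T(V)$, and $\mathcal T(V)$ is the equivariant torsion of the fiber in degree $0$.

\smallskip
The case of a non-effective orbifold reduces to the effective case by taking invariants under the generic isotropy group. By Serre duality, multiplying all $L^2$-metrics by one constant does not change $\tB$.

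\subsection{Lattice indices}\label{s23}
Consider an isomorphism $u:\bigoplus_\alpha H^{\bullet-2i_\alpha}(S_\alpha)\to H^\bullet(Z)$. We call it \emph{balanced} if, for each $S$, the numbers $\dim S+2i_\alpha-\dim Z$ with $S_\alpha=S$ have sum zero. Then $u$ identifies $\bigotimes_\alpha\lambda(S_\alpha)$ with $\lambda(Z)$, and we set
\[
\ell(u)=\log\Big|\sigma_Z\Big/u\Big(\bigotimes_\alpha\sigma_{S_\alpha}\Big)\Big|\;.
\]
Two balanced isomorphisms will occur.

First, let $f:Z'\to Z$ be a stacky blow-up with center $Y_Z$ of codimension $c$. Let $\jmath:E\to Z'$ be the exceptional divisor, $\pi:E\to Y_Z$ the projection, and $\eta=c_1(\OO(-E))$. The Gysin isomorphism is
\[
u_Z:H^\bullet(Z)\oplus\bigoplus_{k=1}^{c-1}H^{\bullet-2k}(Y_Z)\to H^\bullet(Z')\;,\qquad
(\alpha,\beta_k)\mapsto f^*\alpha+\sum_k\jmath_*(\eta^{k-1}\pi^*\beta_k)\;.
\]
A disconnected center is treated component by component.

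Second, let $W$ be a vector bundle on $S$. A \emph{linear fibration} $Z\to S$ is one of the following: $\PP(W)$; $\PP(W\oplus\C)$; a stacky blow-up of $\PP(W\oplus\C)$ along the zero section; or, if $W$ has rank one, the gerbe of $r$-th roots of $W$. Its fiber $\Phi$ has only $(s,s)$-classes. A basis of $H^\bullet(\Phi)$ is given by the powers of the hyperplane class, together with the classes $\jmath_*\eta^{k-1}$ in the third case. We denote by $u_{Z/S}$ the resulting Leray-Hirsch isomorphism.

A \emph{piece} of a pair $(\X,\gamma)$ is a connected component $Z$ of some $\I D_J$, with its label $J$ and its weight $w_Z=w_J$. Let $f$ be as in Theorem \ref{thmA}. Let $\mathsf B$ be the set of $j$ with $D_j\supseteq Y$, and $\mathsf A$ its complement. For $J_1\subseteq\mathsf A$ put $Y_{J_1}=Y\cap D_{J_1}$. Diagonalizing $g$ in a chart gives the following description.
\begin{itemize}
\item[-] The pieces of $\X'$ not lying over $Y$ are the stacky blow-ups $Z'$, along $Z\times_\X Y$, of the pieces $Z$ of $\X$ not lying over $Y$. The weights of $Z$ and $Z'$ agree.
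\item[-] A piece of $\X$ lying over $Y$ is a component $S$ of some $\I Y_{J_1}$.
\item[-] A piece of $\X'$ lying over $Y$ is a linear fibration over such an $S$. It is the projective bundle of an eigenbundle of $g$ in a subbundle of $N$, or a root gerbe.
\end{itemize}
We define
\begin{equation}\label{defl}
\ell(f)=\sum_{Z\text{ not over }Y}w_Z\,\ell(u_Z)+\sum_{Z'\text{ over }Y}w_{Z'}\,\ell(u_{Z'/S})\in\LL\;.
\end{equation}
For a blow-up of a manifold, all these isomorphisms are defined over $\Z$, so $\ell(f)=0$.

Finally, we record how to choose metrics on a stacky or weighted blow-up $f:Z'\to Z$. Take the curvature of a fiberwise positive metric on $\OO(-E)$ which is trivial away from $E$, and add a large multiple of $dd^c$ of a cut-off of $\|s_E\|^2$. The resulting form $\alpha$ is positive on $\ker df$. Hence $f^*\omega+\delta\alpha$ is K\"ahler for small $\delta>0$. It equals $f^*\omega$ outside a prescribed neighborhood of $E$.

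\section{Two properties of the BCOV torsion}\label{s3}

\subsection{Adiabatic limit}\label{s31}
Let $\pi:Z\to S$ be a linear fibration, and fix a Hermitian metric on $W$. On $\PP(W\oplus\C)$ we use the form $dd^c\log(1+|v|^2)$. On its stacky blow-up we add $\delta\,dd^c\psi(|v|^2)$, where $\delta$ is small and $\psi(t)$ is a cut-off of $\log t$ (blow-up) or of $t^{1/r}$ (root). In the other two cases we use the restrictions of such forms to the divisor at infinity or to the exceptional divisor.

In each case we get a closed form $\omega_Z$, obtained by coupling a $\mathrm U(W)$-invariant K\"ahler form on $\Phi$ with the Chern connection. Let $\omega_S$ be a K\"ahler form on $S$, and put $\omega_\e=\omega_Z+\e^{-1}\pi^*\omega_S$ for small $\e>0$. Let $\mathcal T_s=\mathcal T(\Omega^s_{Z/S})$.

The next lemma is a case of \cite{b04} when $\Phi$ is a manifold. We need it for orbifold fibers as well.

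\begin{lemme}\label{van}
The components of degrees $0$ and $2$ of $\sum_s(-1)^s\mathcal T_s$ vanish.
\end{lemme}
\begin{proof}
Fix $(x,h)\in\I S$. We work on the space of all forms on $\Phi$, graded by the total degree. Let $\mathsf N$ be the antiholomorphic degree, $D=\db+\db^*$ and $\Box=D^2$. The form in question is the derivative at $0$ of the regularized Mellin transform of
\begin{equation}\label{str}
\Trs\big[h(\mathsf N+i\omega^H/t)\exp(-B_t^2)\big]
\end{equation}
minus its limit at infinity \cite{bk,ma21}. Here $B_t=\nabla+\sqrt tD-c(K)/(2\sqrt{2t})$, and $K$ is the curvature of the fibration.

Since the structure group is compact (compare \cite{bg}), $K$ is a $2$-form with values in holomorphic Killing fields commuting with $h$. Moreover $\nabla$ commutes with $D$, $\nabla^2$ is the Lie derivative $L_K$ up to sign, and $\omega^H$ is a multiple of a Hamiltonian $\mu$ of $K$. After evaluating on two tangent vectors, we may treat $K$ and $\mu$ as an ordinary vector field and an ordinary function.

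Put $\epsilon=\db\mu\wedge$. The operator $c(K)$ is a multiple of $\epsilon+\epsilon^*$. So, up to degree $2$, we have $B_t^2=t\Box+Q$, where $Q$ is a linear combination, independent of $t$, of
\[
L_K\;,\qquad[\db,\epsilon^*]\;,\qquad[\db^*,\epsilon]\;.
\]
The operator $\epsilon^*$ is the contraction with an antiholomorphic vector field, so it anticommutes with $\partial$. Hence the first two operators commute with $\partial$, and the third with $\partial^*$.

By the K\"ahler identities, each eigenspace of $\Box$ with non-zero eigenvalue is acyclic for $\partial$ and for $\partial^*$. These differentials commute with $h$ and $\mathsf N$. Therefore $\Trs[h\mathsf NAe^{-t\Box}]$ is independent of $t$ when $A$ is the identity or one of the three operators above.

Let $F(t)=\Trs[h\mu e^{-t\Box}]$. The vanishing of supertraces on supercommutators gives
\[
F'(t)=\Trs\big[h\epsilon\db^*e^{-t\Box}\big]=\Trs\big[h\mathsf N[\db^*,\epsilon]e^{-t\Box}\big]\;.
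\]
So $F'$ is constant. Since $F$ is bounded at infinity, $F$ is constant. Thus, in degrees $0$ and $2$, the function \eqref{str} has the form $C_0+C_1/t$. The regularized Mellin transform of $1/t$ is zero, and the lemma follows.
\end{proof}

\begin{prop}\label{adia}
As $\e\to0$, for some constant $C$,
\[
\tB(Z,\omega_\e)=\ell(u_{Z/S})+\chi(\Phi)\tB(S,\omega_S)+\int_{\I S}t(\Phi,h)\,\ctop+C\log\e+o(1)\;.
\]
The number $t(\Phi,h)$ depends only on the K\"ahler orbifold $\Phi$ and its automorphism $h$.
\end{prop}
\begin{proof}
The bundles $\Omega_Z^\bullet$ are filtered with quotients $V_{p,s}=\pi^*\Omega_S^p\otimes\Omega^s_{Z/S}$. The direct image of $V_{p,s}$ is $\Omega_S^p\otimes H^{s,s}(\Phi)$, placed in degree $s$. The second factor is a trivial bundle with a constant metric. The isomorphism $u_{Z/S}$ respects the filtrations. So on determinants it agrees with the isomorphism given by the filtration and the Leray spectral sequence.

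Apply (Q1) to the filtration and (Q3) to each $V_{p,s}$. Sum with the coefficients
\[
(-1)^{p+s}\Big[\Big(p-\frac{\dim S}2\Big)+\Big(s-\frac{\dim\Phi}2\Big)\Big]\;.
\]
By (BC), the Bott-Chern terms have the form $C\log\e+o(1)$; the logarithm comes from rescaling the metric of $S$. The Betti numbers of $\Phi$ are symmetric, so the Quillen metrics on $S$ contribute $\chi(\Phi)\tB(S,\omega_S)$. By Serre duality on $S$, the constant metrics on the spaces $H^{s,s}(\Phi)$ contribute $\chi(S)=\int_{\I S}\ctop$ times a number depending only on $\Phi$.

By \eqref{char}, the torsion forms contribute
\[
\int_{\I S}\Td_h(TS)\ch_h(\xi_S)\sum_s(-1)^s\mathcal T_s
+\int_{\I S}\ctop\sum_s(-1)^s\Big(s-\frac{\dim\Phi}2\Big)\mathcal T_s\;.
\]
The first integral involves only the degrees $0$ and $2$ of $\sum_s(-1)^s\mathcal T_s$, so it vanishes by Lemma \ref{van}. The second involves only the equivariant torsions of the fiber.
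\end{proof}

\subsection{Locality}
Let $f:Z'\to Z$ be a stacky blow-up of a compact K\"ahler orbifold along $Y_Z$. Let $U$ be a neighborhood of $Y_Z$. Let $\omega,\omega'$ be K\"ahler forms on $Z,Z'$ which agree outside a compact subset of $U$.

\begin{prop}\label{loc}
The number $\tB(Z',\omega')-\tB(Z,\omega)-\ell(u_Z)$ depends only on the restriction of these data to $U$. It is continuous when the restricted data vary in a holomorphic family with smoothly varying metrics, $Y_Z$ and its normal bundle being fixed. The compact orbifolds $Z$ need not form a family.
\end{prop}
\begin{proof}
Call a quantity \emph{local} if it has these two properties. We pass from $\Omega_Z^p$ to $f^*\Omega_Z^p$, and then to $\Omega^p_{Z'}$.

\smallskip
\noindent\textbf{Step 1.} For $V=\Omega_Z^p$, the Quillen norm of $f^*:\det H^\bullet(Z,V)\to\det H^\bullet(Z',f^*V)$ is local.

Let $t$ be the coordinate on $\PP^1$. Let $\mathscr Z$ be the stack-theoretic weighted blow-up of $Z\times\PP^1$ along $Y_Z\times\{0\}$, with weight $r$ for the equations of $Y_Z$ and weight $1$ for $t$. Its fiber at $\infty$ is $Z_\infty\simeq Z$. Its fiber at $0$ is a reduced divisor $A+B$. Here $A\simeq Z'$, and $B\to Y_Z$ is a bundle with fiber $\PP^c$ or the weighted projective line $\PP(r,1)$.

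Pull $V$ back to $\mathscr Z$ and consider the exact sequences
\begin{gather*}
0\to V(-Z_\infty)\to V\to V|_{Z_\infty}\to0\;,\qquad
0\to V(-A)\to V\to V|_A\to0\;,\\
0\to V(-A-B)\to V(-A)\to V(-A)|_B\to0\;.
\end{gather*}
The bundle $V(-A-B)\simeq V(-Z_\infty)$ is acyclic, being the pull-back of $V\boxtimes\OO(-1)$. The bundle $V(-A)|_B$ is acyclic, because $\OO(-A)$ is $\OO(-1)$ on the fibers of $B$. So $V(-A)$ is acyclic, and the three sequences compose to $f^*$ on determinants, up to sign.

Choose a K\"ahler form on $\mathscr Z$ which is the product of $\omega$ and the Fubini-Study form outside $U\times\PP^1$. Choose a metric on $\OO(-B)$ which is trivial there. Give $\OO(-A-B)\simeq\OO(-Z_\infty)$ the Fubini-Study metric, which determines a metric on $\OO(-A)$.

Now apply (Q2) three times. Outside $U\times\PP^1$, the integrand of the third sequence is zero. There, the integrands of the first two are exchanged by $t\mapsto1/t$, and they occur with opposite signs. What remains consists of integrals over $U$ and the analytic torsion of the acyclic bundle $V(-A)|_B$. These are local. So is the anomaly (Q1) between $\omega'$ and the induced metric on $A$.

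\smallskip
\noindent\textbf{Step 2.} We compare $f^*\Omega_Z^p$ with $\Omega_{Z'}^p$, following \cite[\S3.3]{z}.

Put $F_s=f^*\Omega_Z^p+\Omega^p_{Z'}(-sE)$ and $G_s=F_s/F_{s+1}$. For an ordinary blow-up, use coordinates $(\nu,v,y)$ in which $f$ is $(\nu,\nu v,y)$. Then $F_s$ has the basis
\[
\nu^{\min(s,k)}(d\nu)^e\,dv_{\alpha_1}\cdots dv_{\alpha_k}\,dy_{\beta_1}\cdots dy_{\beta_{p-k-e}}\;,\qquad e\in\{0,1\}\;.
\]
So $F_s$ is locally free, and it equals $f^*\Omega_Z^p$ for large $s$. The sheaf $G_s$ is a bundle on $E$, filtered with quotients
\[
\pi^*\Omega_{Y_Z}^{p-k-e}\otimes\Omega^k_{E/Y_Z}\otimes\OO(-E)^{s+e}\;,\qquad k>s\;.
\]
By Bott's formula these are acyclic when $s+e\geqslant1$. Thus $G_s$ is acyclic for $s\geqslant1$, and $G_0\to\Omega_E^p/\pi^*\Omega_{Y_Z}^p$ is an isomorphism on cohomology. Hence
\[
H^\bullet(E,G_0)=H^{p,\bullet}(E)/H^{p,\bullet}(Y_Z)\;.
\]
Restriction to $E$ identifies the Gysin summands of $u_Z$ with this quotient, by a map which depends only on the normal bundle.

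For a root construction, the non-zero quotients are $G_s=\Omega_E^{p-1}\otimes\OO(-E)^{s+1}$ with $0\leqslant s\leqslant r-2$. They are acyclic, since $\mu_r$ acts on them by a non-trivial character.

Give the $F_s$ metrics which coincide outside $U$. By (Q2), the norms of the isomorphisms attached to $0\to F_{s+1}\to F_s\to G_s\to0$ are local. The Quillen metrics of the $G_s$ are local too, since they live on $E$ and the cohomology is constant in families. The norm of $\sigma_{Y_Z}$ does not need separate treatment, as it is determined by these metrics and the map above. Combining with Step 1 and summing with the coefficients of $\xi_Z$ gives the proposition.
\end{proof}

\section{The BCOV invariant of an orbifold pair}

\subsection{Construction}\label{s41}
Let $(\X,\gamma)$ be a Calabi-Yau pair. Choose a K\"ahler form $\omega$ and metrics on the bundles $L_j=\OO(D_j)$, whose canonical sections we denote by $s_j$. The section $\gamma\prod_js_j^{d(1-a_j)}$ has neither zeros nor poles. On $D_J$ we have $K_\X=K_{D_J}\otimes\bigotimes_{j\in J}L_j^{-1}$. Using the metric induced by $\omega$ on $K_{D_J}$, define the smooth function
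\[
\varphi_J=\frac1d\log\Big\|\gamma\prod_js_j^{d(1-a_j)}\Big\|^2\quad\text{on }D_J\;.
\]

Let $j\notin J$. A component $S$ of $\I^2D_J$ lies over $D_j$ if $(g,h)$ acts non-trivially on $L_j$. Otherwise it is transverse to $D_j$. In the transverse case put $S_j=S\times_\X D_j$, and let $\widetilde c$ be the Bott-Chern form of $0\to TS_j\to TS\to L_j\to0$, with $dd^c\widetilde c=c(TS)-c(TS_j)c(L_j)$. Set
\[
\beta_{J,j}=\sum_{S\text{ transverse}}\Big(\int_S\ctop\log\|s_j\|^2-\int_{S_j}\widetilde c\Big)\;.
\]
We define
\begin{equation}\label{deftau}
\tau(\X,\gamma)=\sum_Jw_J\Big(\tB(\I D_J,\omega)-\frac1{12}\int_{\I^2D_J}\ctop\,\varphi_J-\frac1{12}\sum_{j\notin J}(a_j-1)\beta_{J,j}\Big)\;.
\end{equation}

\begin{thm}\label{indep}
The number $\tau(\X,\gamma)$ does not depend on the metrics.
\end{thm}
\begin{proof}
Any two choices belong to a smooth family parameterized by $\PP^1$. We compute $dd^c$ on $\PP^1$. Put $M_{J,j}=\int_{\I^2D_J}\ctop\,c_1(L_j)$. By (Q1), \eqref{char} and Lemma \ref{avg},
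\[
dd^c\tB(\I D_J,\omega)=\frac1{12}\int_{\I^2D_J}\ctop\,c_1(TD_J)\;.
\]
By the Poincar\'e-Lelong formula,
\begin{equation}\label{pl}
\begin{split}
dd^c\varphi_J&=c_1(TD_J)+\sum_{j\in J}a_jc_1(L_j)+\sum_{j\notin J}(a_j-1)c_1(L_j)\;,\\
dd^c\beta_{J,j}&=M_{J\cup\{j\},j}-M_{J,j}\;.
\end{split}
\end{equation}
In the second line, the components lying over $D_j$ occur in both terms and cancel. Hence
\[
12\,dd^c\tau(\X,\gamma)=-\sum_j\sum_{J\not\ni j}\big(a_jw_{J\cup\{j\}}+(a_j-1)w_J\big)M_{J\cup\{j\},j}=0\;.
\]
A harmonic function on $\PP^1$ is constant.
\end{proof}

The definition is unchanged if we add a divisor with $a_j=1$, split a $D_j$ into connected components, or replace $\gamma$ by a power. By \eqref{gb},
\begin{equation}\label{scale}
\tau(\X,z\gamma)=\tau(\X,\gamma)-\frac{\chi(\X,\gamma)}{12}\log|z|^{2/d}\qquad\text{for }z\in\C^*\;.
\end{equation}

For a manifold, regroup the Bott-Chern terms of \eqref{deftau} by means of $(a_j-1)w_J=-a_jw_{J\cup\{j\}}$. The term indexed by $J$ is then independent of the metrics on $L_j|_{D_J}$ for $j\in J$. Taking the metrics induced by $\omega$ gives the definition in \cite[\S4.2]{z}.

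\subsection{Projective bundles}
Keep the notation of \S\ref{s23}. Let $P=\PP(N\oplus\C)$, with projection $\pi$ to $Y$. The leading term of $\gamma$ along $Y$ is a meromorphic form $\gamma_0$ on $P$. In a local frame of $N$ it reads
\begin{equation}\label{g0}
\gamma_0=\gamma_Y\,(dz_1\cdots dz_c)^d\prod_{j\in\mathsf B}z_j^{d(a_j-1)}\;,
\end{equation}
where $\gamma_Y$ is a meromorphic pluricanonical form on an open subset of $Y$.

The divisors of $(P,\gamma_0)$ are the $\pi^{-1}(Y\cap D_j)$ for $j\in\mathsf A$, the hyperplane bundles $z_j=0$ for $j\in\mathsf B$, and the divisor at infinity, with $a_\infty=-a_Y\neq0$. Let $f_0:P'\to P$ be the stacky blow-up along the zero section. Let $\mathcal P$ be $P$ or $P'$. A label for $\mathcal P$ has the form $J_1\cup J_2$, where $J_1\subseteq\mathsf A$ and $J_2$ indexes divisors of the fiber. Each piece $Z$ of $\mathcal P$ is a linear fibration over a component $S$ of $\I Y_{J_1}$.

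\begin{lemme}\label{vert}
Fix $J_1$, and a point of $\I Y_{J_1}$ (resp.\ $\I^2Y_{J_1}$). Let $\Phi_{J_2}$ be the fiber over this point of the inertia (resp.\ double inertia) of the stratum labeled $J_1\cup J_2$. Then $\sum_{J_2}w_{J_2}\chi(\Phi_{J_2})=0$ (resp.\ $\sum_{J_2}w_{J_2}\int_{\Phi_{J_2}}\ctop=0$).
\end{lemme}
\begin{proof}
The elements $g$ and $h$ lie in a maximal torus of $\mathrm{GL}(N_y)$ preserving the hyperplanes $z_j=0$. We localize at the fixed points $p$ of this torus. Since $1+(1-a_j)/a_j=a_j^{-1}$, both sums equal
\[
\sum_pr_p\prod_{D_j\ni p}a_j^{-1}\;.
\]
Here the product runs over the divisors of the fiber, and $r_p$ is $r$ at the root point and $1$ elsewhere. Indeed, at the root point $g$ has $r$ lifts, while $(g,h)$ has $r^2$ lifts, each of mass $1/r$.

Put $a_j=1$ for the remaining coordinate hyperplanes. For $P$, the sum is $(a_1+\dots+a_c+a_\infty)/(a_1\cdots a_ca_\infty)=0$. Passing to $P'$ does not change the contribution of the origin. For a blow-up this is the identity $\sum_ka_Y^{-1}\prod_{j\neq k}a_j^{-1}=\prod_ja_j^{-1}$, and for a root it is $r/(ra_Y)=1/a_Y$.
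\end{proof}

\begin{prop}\label{bundle}
Theorem \ref{thmA} holds for $f_0$.
\end{prop}
\begin{proof}
Put $\ell(\mathcal P/Y)=\sum_Zw_Z\,\ell(u_{Z/S})$. Our choice of Leray-Hirsch bases gives $\ell(f_0)=\ell(P'/Y)-\ell(P/Y)$. We claim that
\begin{equation}\label{claim}
\tau(\mathcal P,\gamma_0)-\ell(\mathcal P/Y)=\sum_{J_1\subseteq\mathsf A}w_{J_1}\int_{\I^2Y_{J_1}}t_{\mathcal P}(g,h)\,\ctop\;,
\end{equation}
where $t_{\mathcal P}(g,h)$ depends only on the action of $(g,h)$ on $N_y$, the hyperplanes $z_j=0$ with their coefficients $a_j$, and the kind of stacky blow-up.

Choose a metric on $N$ for which the lines $L_j^{-1}\subseteq N^*$, $j\in\mathsf B$, are orthogonal. Use the forms $\omega_\e$ of \S\ref{s31}. For $j\in\mathsf A$, pull the metric of $L_j$ back from $Y$. For the divisors of the fiber, use the metrics induced by that of $N$. In a unitary frame adapted to the hyperplanes, all the data on a fiber are then standard. We let $\e\to0$ in \eqref{deftau}. The left side does not depend on $\e$, so the multiples of $\log\e$ must cancel, and we omit them.

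By Proposition \ref{adia}, the torsion terms tend to $\ell(\mathcal P/Y)$, plus terms of the form \eqref{claim}, plus multiples of the numbers $\tB(S,\omega_Y)$. The coefficients of the latter vanish by Lemma \ref{vert}.

Next, let $\Sigma$ be a component of $\I^2Y_{J_1}$, and consider a component of the double inertia of a stratum above $\Sigma$. By (BC), its top Chern form tends to $\pi^*\ctop(\Sigma)$ times the relative top Chern form. By \eqref{g0}, the function $\varphi_{J_1\cup J_2}$ tends to the sum of a function on $Y_{J_1}$, independent of $J_2$, and a standard function on the fiber. The first summand contributes zero by Lemma \ref{vert}. The second contributes $\int_\Sigma\ctop$ times a fiber integral.

For $j\in\mathsf A$, (BC) shows that the $\beta$-term tends to the corresponding term on $\Sigma$, multiplied by the integral of $\ctop$ over the fiber. These terms cancel by Lemma \ref{vert}. For a divisor of the fiber, the $\beta$-term tends to $\int_\Sigma\ctop$ times the corresponding term on the fiber. This proves \eqref{claim}.

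By \eqref{gb}, the right side of \eqref{claim} is
\[
\int_{|Y|}\Big(\prod_{j\in\mathsf A,\;y\in D_j}a_j^{-1}\Big)\frac1{|G_y|}\sum_{gh=hg}t_{\mathcal P}(g,h)\,d\chi(y)\;.
\]
Applying \eqref{claim} with $Y$ replaced by $[\mathrm{pt}/G_y]$ gives $\Delta(f_y)=|G_y|^{-1}\sum_{gh=hg}(t_{P'}-t_P)(g,h)$. This yields the formula for $\Delta(f_0)$. Finally $\chi(P',\gamma_0)=\chi(P,\gamma_0)=0$ by Lemma \ref{vert}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{s43}
\ \smallskip

\noindent\textbf{Step 1.} We set up the deformation to the normal cone.

Let $\mathcal M$ be the blow-up of $\X\times\PP^1$ along $Y\times\{0\}$. For $z\in\C^*$, let $\X_z\simeq\X$ be its fiber, and let $\X_0=P$ be the exceptional divisor. The strict transform $\mathscr Y$ of $Y\times\PP^1$ meets $P$ in the zero section. Near $\mathscr Y$, the $\X_z$ and their divisors form a smooth family. In coordinates $x_k=zv_k$ normal to $Y$, we see that $\gamma_z=z^{-da_Y}\gamma$ extends near $\mathscr Y$ to $z=0$, with limit $\gamma_0$.

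Let $\mathcal M'$ be the stacky blow-up of $\mathcal M$ along $\mathscr Y$. It induces stacky blow-ups $f_z$ of the pairs $(\X_z,\gamma_z)$, including $f_0$. Fix a small neighborhood $\mathscr U$ of $\mathscr Y$. Choose K\"ahler forms on $\mathcal M$ and $\mathcal M'$, and metrics on the line bundles of the divisors, which agree outside a compact subset of $\mathscr U$. We require $\|s_E\|=1$ there, and also $\|s_Y\|=1$ in the case of a root. For the divisor at infinity of $P$, we take $\|s_\infty\|=1$ on $\mathscr U\cap P$.

\smallskip
\noindent\textbf{Step 2.} The function $z\mapsto\Delta(f_z)$ is continuous at $0$.

Use \eqref{deftau} and \eqref{defl}. The pieces lying over the center, and their indices $\ell(u_{Z'/S})$, do not depend on $z$. Their metrics vary smoothly, so their torsions are continuous. The other pieces come in pairs $Z'\to Z$ of equal weight. For these, $\tB(Z')-\tB(Z)-\ell(u_Z)$ is continuous by Proposition \ref{loc}, and it vanishes if $Z$ does not meet the center.

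The integrands of the correction terms agree outside $\mathscr U$. Inside $\mathscr U$ they vary smoothly, apart from logarithmic singularities along smooth families of divisors. So their difference is continuous as well.

\smallskip
\noindent\textbf{Step 3.} By \eqref{scale}, for $z\neq0$,
\[
\Delta(f_z)=\Delta(f)+\frac{a_Y}{12}\big(\chi(\X',f^*\gamma)-\chi(\X,\gamma)\big)\log|z|^2\;.
\]
Since $a_Y\neq0$, Step 2 forces $\chi(\X',f^*\gamma)=\chi(\X,\gamma)$ and $\Delta(f)=\Delta(f_0)$. The maps $f$ and $f_0$ have the same linear models, so Proposition \ref{bundle} gives the theorem. \qed

\section{McKay correspondence}

\subsection{Lattices over a base}
We first express the indices $\ell(f)$ as differences, up to local terms. Fix a projective variety $X$. Let $Z$ be a connected projective orbifold of dimension $m$ with a morphism $p:|Z|\to X$, and put $K_Z=Rp_*\Q$. By the decomposition theorem \cite{bbd}, $K_Z\simeq\bigoplus_k\mathscr P_k[-k]$, where $\mathscr P_k={}^p\mathcal H^k(K_Z)$ is semisimple. For a perverse sheaf $\mathscr P$, put
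\[
\eta(\mathscr P)=\bigotimes_b\big(\det H^b(X,\mathscr P)\big)^{(-1)^b}\;,\qquad
\lambda(\mathscr P)=\bigotimes_b\big(\det H^b(X,\mathscr P)\big)^{(-1)^bb}\;.
\]
The perverse filtration gives a canonical isomorphism, up to sign,
\[
\lambda(Z)=\bigotimes_k\big(\lambda(\mathscr P_k)\otimes\eta(\mathscr P_k)^{k-m}\big)^{(-1)^k}\;.
\]

For each isomorphism class of simple summands $\mathscr P$ of such complexes, choose a rational generator $v(\mathscr P)$ of $\lambda(\mathscr P)$. The hard Lefschetz isomorphisms $H^{-b}(X,\mathscr P)\simeq H^b(X,\mathscr P)$ commute with morphisms of perverse sheaves. So every automorphism of a direct sum of such sheaves acts trivially on its line $\lambda$. Therefore $v$ extends multiplicatively and canonically to direct sums.

The cohomology sheaves of $\mathscr P_k$ are the graded pieces of the perverse filtration on the sheaves $R^bp_*\Q$. The images of the sheaves $R^bp_*\Z$ induce constructible lattices in them. The determinants of the derived global sections of these lattices give a generator $e_k$ of $\eta(\mathscr P_k)$. Define
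\[
\iota(Z)=\log\Big|\sigma_Z\Big/\bigotimes_k\big(v(\mathscr P_k)\otimes e_k^{k-m}\big)^{(-1)^k}\Big|\;.
\]
This is the logarithm of a rational number. We extend $\iota$ additively to disconnected orbifolds. For a pair over $X$, we put $\iota(\X,\gamma)=\sum_Zw_Z\,\iota(Z)$, summed over the pieces.

\begin{lemme}\label{iota}
Let $f$ be a stacky blow-up of a projective pair over $X$. Then
\[
\ell(f)=\iota(\X',f^*\gamma)-\iota(\X,\gamma)+\int_X\ell_x\,d\chi(x)\;.
\]
The number $\ell_x$ does not depend on $v$. It is determined by the restriction of $f$, of the divisors and of their coefficients to an arbitrarily small neighborhood of $x$. It is zero for a blow-up of a manifold.
\end{lemme}
\begin{proof}
Each isomorphism $u$ in \eqref{defl} is built from pull-backs, Chern classes and Gysin maps. So it comes from a natural isomorphism $\bigoplus_\alpha K_{S_\alpha}[-2i_\alpha]\to K_Z$ on $X$. The induced isomorphisms of perverse cohomology preserve the generators $v$.

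They need not preserve the lattices. However, two constructible lattices in one sheaf give generators whose logarithmic ratio is the Euler integral of the logarithm of their stalkwise index. Since $u$ is balanced, the factors $e_k$ produced by the shifts cancel. We obtain
\[
\ell(u)=\iota(Z)-\sum_\alpha\iota(S_\alpha)+\int_X\ell_x(u)\,d\chi(x)\;,
\]
where $\ell_x(u)$ is an integral combination of the logarithms of the indices at $x$. These indices equal $1$ when $u$ is an isomorphism over $\Z$.

Now sum over \eqref{defl}. For a component $S$ of $\I Y_{J_1}$, the term $-\iota(S)$ gets the coefficient
\[
\sum_{Z\text{ not over }Y}w_Z(c_Z-1)+\sum_{Z'\text{ over }S}w_{Z'}\chi(\Phi)\;.
\]
The first sum is over the pieces whose center contains $S$ as a component, of codimension $c_Z$. Subtracting the identities of Lemma \ref{vert} for $P'$ and $P$ shows that this coefficient is the total weight of the pieces of $\X$ equal to $S$. The formula follows.
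\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\ \smallskip

\noindent\textbf{Step 1.} We pass from $\X$ to a functorial resolution.

The destackification theorem \cite[Theorem B]{br} provides a sequence of stacky blow-ups $\X_k\to\dots\to\X_0=\X$ with the following properties. The centers are smooth and have normal crossings with the exceptional divisors. The space $M=|\X_k|$ is a projective manifold, and $\X_k\to M$ is an iterated root construction along a simple normal crossing divisor. The sequence is functorial for \'etale maps which preserve the isotropy groups. (For diagonalizable isotropy groups this is \cite[Theorem 1.2]{be}.)

All the coefficients $a_j$ and $a_Y$ which occur are positive. So Theorem \ref{thmA} and Lemma \ref{iota} apply to each step of $\X\leftarrow\X_k\to M$. Pushing the Euler integrals forward to $X$, we get
\begin{equation}\label{step1}
\tau(\X,\gamma)-\tau(M,\gamma)=\iota(\I\X)-\iota(M,\gamma)+\int_X\mathfrak c_1(x)\,d\chi(x)\;.
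\end{equation}
The number $\mathfrak c_1(x)$ depends only on the germ of the sequence over $x$, with its coefficients $a_j$. The coefficients are determined by the sequence, since $\gamma$ has neither zeros nor poles on $\X$. Near $x$, the orbifold $\X$ is \'etale equivalent to $[T_x\X/G_x]$ by maps preserving the isotropy groups. By functoriality, $\mathfrak c_1(x)$ depends only on $(G_x,T_x\X)$. Note that \eqref{step1} does not require a crepant resolution.

\smallskip
\noindent\textbf{Step 2.} We pass from $M$ to $\widetilde X$.

By resolution of singularities and weak factorization \cite[Theorem 0.3.1]{akmw}, $M$ and $\widetilde X$ are linked by blow-ups of projective manifolds over $X$, with centers having normal crossings with the boundary. The form $\gamma$ is holomorphic on each of these manifolds. Lemma \ref{iota} gives $\iota(M,\gamma)=\iota(\widetilde X)$.

For a manifold $Z$, put $p_Z(s)=\sum_k(-1)^kb_k(Z)e^{(k-\dim Z)s}$. This is an even function, with $p_Z(0)=\chi(Z)$. Fu and Zhang \cite[\S5]{fz} show that, for universal constants $A_1$ and $A_2$, the number
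\[
\tau(M,\gamma)+\sum_Jw_J\big(A_1\dim(D_J)\chi(D_J)+A_2\,p_{D_J}''(0)\big)
\]
is unchanged by such blow-ups. On the other hand, the invariance of the stringy Poincar\'e function \cite{ba} reads
\[
p_{\widetilde X}(s)=\sum_Jp_{D_J}(s)\prod_{j\in J}\frac{\sinh((1-a_j)s)}{\sinh(a_js)}\;,
\]
where the $D_J$ are the strata of $M$. Expand this identity to order $s^2$. It expresses $\chi(\widetilde X)$ and $p''_{\widetilde X}(0)-\sum_Jw_Jp''_{D_J}(0)$ as linear combinations of the $\chi(D_J)$. Hence
\[
\tau(M,\gamma)-\tau(\widetilde X,\gamma)=\sum_JC_J\,\chi(D_J)\;,
\]
where $C_J$ depends only on $n$ and $(a_j)_{j\in J}$. By functoriality, the right side is $\int_X\mathfrak c_2(G_x,T_x\X)\,d\chi(x)$ for a universal function $\mathfrak c_2$.

\smallskip
\noindent\textbf{Step 3.} The normalizing terms in \eqref{norm} agree for $\X$ and $\widetilde X$, since $\chi(\I\X)=\chi(\widetilde X)$ by Theorem \ref{thmA}. This proves the formula, with $\mathfrak c=\mathfrak c_1+\mathfrak c_2$ and
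\[
\log q=\iota(\I\X)-\iota(\widetilde X)\;.
\]
The other terms of the formula do not involve $v$, so $q$ is independent of $v$.

A homeomorphism between two diagrams $|\I\X|\to X\leftarrow\widetilde X$ transports the complexes $K_Z$, their integral structures and their indecomposable summands. It preserves perverse degrees, which are defined by conditions on the dimensions of the supports of stalks and costalks. So it transports a choice of $v$ for one diagram to a choice for the other, and it preserves $q$. \qed

\begin{rem}\label{remtype}
The numbers $\tau$ and $q$ are invariant under complex conjugation. So we may replace $\mathfrak c(G,V)$ by its mean with $\mathfrak c(G,\overline V)$. In the setting of \cite{yo}, the representations $T_x\X$ take values in $\mathrm{SL}_3(\C)$. Two such representations which are isomorphic over $\R$ have the form $V_1\oplus V_2$ and $V_1\oplus\overline V_2$, where $V_1$ and $V_2$ have real determinants. One summand has dimension at most one, so the two representations are isomorphic or conjugate. In that setting, therefore, only the underlying real orbifold matters.
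\end{rem}

\subsection{Proof of Theorem \ref{thmC}}
Let $L(\zeta,s)=\sum_{n\geqslant1}\zeta^nn^{-s}$ and $R_1(\zeta)=\mathrm{Re}\big(2L'(\zeta,-1)+L(\zeta,-1)\big)$. Bismut's equivariant $R$-genus $R_h$ is the additive class attached to the series $2i\Lambda(\theta)+R_1(e^{i\theta})x+\cdots$. The distribution relation
\begin{equation}\label{dist}
\sum_{\zeta^k=\zeta_0}L(\zeta,s)=k^{1-s}L(\zeta_0,s)
\end{equation}
shows that $R_1$, viewed as a function with values in $\R/\LL$, satisfies the hypothesis of Lemma \ref{avg}. For a Calabi-Yau pair, set
\[
\rho(\X,\gamma)=\sum_Jw_J\int_{\I^2D_J}\Big(\kappa_{D_J}\ctop-R_1(1)\,\csub\,c_1(TD_J)\Big)\;,\qquad\tau^\natural=\tau-\rho\;.
\]
We will show that stacky blow-ups preserve $\tau^\natural$ modulo $\LL$.

\smallskip
\noindent\textbf{Step 1.} Modulo $\LL$, the formula of Theorem \ref{thmA} holds with $\Delta$ replaced by the change of $\rho$.

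The number $\rho$ is an integral of characteristic forms. So the deformation of \S\ref{s43} reduces the claim to $P'\to P$. Over a component $\Sigma$ of $\I^2Y_{J_1}$, split the tangent bundles into their base and fiber parts, and expand the integrand. The terms which involve the fiber only through its top Chern class cancel by Lemma \ref{vert}. The terms which involve the base only through $\ctop(\Sigma)$ give the required Euler integral.

Three mixed terms remain. They contain the fiber integrals of the relative $\ctop$ multiplied by $\sum_\alpha\Lambda(\theta_\alpha)$, by $\ct$, and by the relative $c_1$, where the eigenvalues are those of the fiber. Localize at the fixed points of a torus, using the splitting principle for the third. Each integral becomes a sum over the ends of invariant curves of an odd function of the tangent character. In the first two, only curves fixed by $g$ occur. The two ends of a curve have opposite characters and cancel, unless one of them is the root point.

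At the root point we sum over the lifts. For the $c_1$-term, the mass $r$ compensates the division of the weight by $r$. For the other two, \eqref{dist} gives
\[
\frac1r\sum_{e^{ir\theta'}=e^{i\theta}}\cot\frac{\theta'}2=\cot\frac\theta2\;,\qquad
\frac1r\sum_{e^{ir\theta'}=e^{i\theta}}\Lambda(\theta')=\Lambda(\theta)-\frac12\cot\Big(\frac\theta2\Big)\log r\;,
\]
with the convention $\cot0=0$. So the only surviving term is $\log r$ times an integral over $\I^2Y_{J_1}$ of $\ctop$ against products of two cotangents. This integral lies in a cyclotomic field. The Galois group acts on it through the automorphisms $h\mapsto h^b$ of $\I^2Y_{J_1}$, so it is rational. The claim follows.

\smallskip
\noindent\textbf{Step 2.} Let $G$ act linearly on $V$, and let $\Phi$ be $\PP(V\oplus\C)$ or its blow-up at the origin, with the form of a linear model. Then $\tau^\natural([\Phi/G],\gamma)\equiv0$.

Use the standard metrics. For each commuting pair $(g,h)$, choose a unitary basis of eigenvectors adapted to the hyperplanes. It gives models over $\Z$ of $\Phi$, of its strata $\Phi_J$ and of their fixed loci. These models are smooth, and $g$, $h$ come from actions of group schemes of roots of unity. The divisor of $\gamma$ has no vertical component; the scale of $\gamma$ is irrelevant by Lemma \ref{vert}.

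Let $Z$ be a component of $\Phi_J^g$. The Hodge cohomology of its model is free and generated by algebraic classes, and $h$ acts trivially on it. Let $s$ be an integral generator of $\det H^\bullet(Z,\Omega^p)$. The arithmetic Lefschetz formula \cite[Theorem 7.14]{kr}, in the form over $\Z$ used in \cite[\S2]{kr2}, states that
\begin{equation}\label{alf}
\log|s|^2_{L^2}+\theta'_{p,h}(0)=-2\,\widehat{\deg}\big(\widehat\Td_h(TZ)\widehat\ch_h(\Omega^p)\big)+\int_{Z^h}\Td_h(TZ)\ch_h(\Omega^p)R_h(TZ)\;.
\end{equation}
Here $\theta'_{p,h}(0)$ is the equivariant torsion, and the arithmetic degree is taken on the fixed scheme.

Sum \eqref{alf} with the coefficients of $\xi_Z$, then over $Z$, and apply $|G|^{-1}\sum_{gh=hg}$. The left side becomes $\tB(\I[\Phi_J/G],\omega)$ modulo $\LL$, because algebraic classes are rational up to powers of $2\pi i$. By \eqref{char} and Lemma \ref{avg}, the terms with $R_h$ become the summand of $\rho$ indexed by $J$, modulo $\LL$. The same identities hold for arithmetic Chern classes. They turn the arithmetic terms into
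\begin{equation}\label{arith}
\frac1{|G|}\sum_{gh=hg}\frac16\,\widehat{\deg}\big(\widehat c_\mathrm{top}(T\Phi_J^{g,h})\,\widehat c_1(T\Phi_J)\big)\;.
\end{equation}

The identities \eqref{pl} lift to arithmetic Chow groups \cite{gs}. The first becomes
\[
\widehat c_1(T\Phi_J)+\sum_{j\in J}a_j\widehat c_1(L_j)+\sum_{j\notin J}(a_j-1)\widehat c_1(L_j)=(0,\varphi_J)\;.
\]
The second becomes $\widehat M_{J\cup\{j\},j}-\widehat M_{J,j}=\frac12\beta_{J,j}$, where $\widehat M_{J,j}$ is the arithmetic degree corresponding to $M_{J,j}$. Recall that $\widehat{\deg}(0,\alpha)=\frac12\int\alpha$. The computation in the proof of Theorem \ref{indep} now shows that the sum of the terms \eqref{arith}, with weights $w_J$, cancels the correction terms in \eqref{deftau}. Hence $\tau\equiv\rho$.

\smallskip
\noindent\textbf{Step 3.} We treat the linear models of root constructions.

Let $G$ act on $\PP^1$ through a character $\psi$, and let $\gamma=(z^adz/z)^d$. Let $\delta(\psi,a)$ be the change of $\tau^\natural$ under the $r$-th root construction at $0$. Taking roots at both $0$ and $\infty$ gives $[\PP^1/\widetilde G]$, where $\widetilde G=\{(g,t):t^r=\psi(g)\}$. This is covered by Step 2. So Theorem \ref{thmA} and Step 1 give
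\[
\delta(\psi,a)+\delta(\overline\psi,-a)\equiv0\;.
\]
Complex conjugation gives $\delta(\overline\psi,-a)=\delta(\psi,-a)$. To conclude that $\delta\equiv0$, it suffices to show that $\delta(\psi,a)$ does not depend on $a$ modulo $\LL$.

Only the correction terms of the root stack need to be examined. Choose a rotation invariant metric, and give $\OO(p)|_p$ the metric of the tangent line, for $p=0,\infty$. Put $z=\nu_0^r=\nu_\infty^{-1}$. The coefficients at the two poles are $ra$ and $-a$. Modulo $\LL$, an isolated point of the double inertia over $p$ contributes a rational multiple of $\log|d\nu_p|^2$, which is independent of $a$. A one-dimensional component contributes a term independent of $a$, plus a rational multiple of
\[
a\Big(\int c_1\log|z|^2-\log|d\nu_0|^2+\log|d\nu_\infty|^2\Big)\;.
\]
Write $t=\log|z|^2$ and $F(t)=\log|dz/z|^2$. Then
\[
\int c_1\log|z|^2=\int_\R tF''dt=\big[tF'-F\big]_{-\infty}^{+\infty}=\log|r\,d\nu_0|^2-\log|d\nu_\infty|^2\;.
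\]
So the expression above is $a\log r^2\equiv0$.

\smallskip
\noindent\textbf{Step 4.} By Steps 2 and 3, the change of $\tau^\natural$ in every linear model lies in $\LL$. By Theorem \ref{thmA} and Step 1, the same is true for every stacky blow-up. Destackification and weak factorization link $\X_1$ and $\X_2$ by stacky blow-ups with positive coefficients $a_j$. Since $c_1(\X_k)=0$, we have $\rho(\X_k,\gamma)=\kappa(\X_k)$. The normalizing terms in \eqref{norm} agree by Theorem \ref{thmA}. This proves Theorem \ref{thmC}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Give $C^3$ a flat metric with rational K\"ahler class. Its torsions vanish, since $\sum_q(-1)^qq\binom3q=0$. For $h\neq1$, the equivariant torsions vanish because $h$ fixes no non-trivial character of $C^3$. The twisted sectors are points. The cohomology of $\X$ outside degree $3$ consists of $(p,p)$-classes, so the logarithms of the relevant covolumes and of the volume lie in $\LL$. Hence $\tau(\X)\equiv0$.

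The function $\kappa_\X$ is non-zero only for $g=1$ and $h\neq1$. This gives $54$ points of mass $1/3$. At each of them,
\[
\kappa_\X=-9\Lambda\Big(\frac{2\pi}3\Big)\cot\frac\pi3\equiv-\frac92\log\frac{\Gamma(1/3)}{\Gamma(2/3)}\equiv-9\log\Gamma(1/3)\;.
\]
Theorem \ref{thmC} gives $\tau(\widetilde X)\equiv162\log\Gamma(1/3)$. This number is not in $\LL$, because $\Gamma(1/3)$ and $\pi$ are algebraically independent \cite{chu}. The invariant of \cite{fz} for $C^3/\mu_3$ equals $\tau(\widetilde X)$ by \cite[Theorem B]{fz}.
\end{proof}

\end{document}
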